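\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\newcommand{\B}{{\mathsf B}}
\newcommand{\boT}{{\mathbb T}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Infinite summation and the exchange problem of Crawley and J\'onsson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every infinite cardinal $\kappa$, a module which has the exchange property for direct sums of fewer than $\kappa$ modules, but not for direct sums of $\kappa$ modules. In particular, the finite exchange property does not imply the exchange property, which answers a question raised by Crawley and J\'onsson in 1964. The countable exchange property does not imply it either. The examples exist over a fixed eight-dimensional algebra over any field. They come from a normal form for certain rings equipped with an infinite summation operation.
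\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Crawley and J\'onsson~\cite{CJ} derived their refinement theorems for infinite direct sums from an abstract form of Steinitz's exchange lemma. Given a cardinal $\lambda$, a module $M$ has the \emph{$\lambda$-exchange property} if, whenever $M$ is a direct summand of $A=\bigoplus_{i\in I}A_i$ with $|I|\le\lambda$, there are submodules $B_i\subset A_i$ such that
\[
A=M\oplus\bigoplus\nolimits_{i\in I}B_i.
\]
The \emph{finite exchange property} requires this for all finite $\lambda$, and the \emph{exchange property} for all $\lambda$. Crawley and J\'onsson showed that the $2$-exchange property implies the finite one, and asked whether it implies the full one.

In a general abelian category the answer is negative, for a reason which can be read off from the work of Positselski and \v S\v tov\'\i\v cek~\cite{PS} on infinite summation and exactness. Let $\B$ be an abelian category with coproducts and a projective generator $P\ne0$. By \cite[Theorems~2.3 and~3.3]{PS}, inverse limits are exact in $\B$ if and only if the maps $\eta\colon P^{(I)}\to P^I$ are epimorphisms, and if and only if the monad $I\mapsto\Hom_\B(P,P^{(I)})$ has \emph{limit terms}. A limit term for $\omega$ is a section $t\colon P\to P^{(\omega)}$ of the summation map all of whose components vanish. Such a summand cannot be exchanged. Indeed, we would obtain an isomorphism $P\to\coprod_i P/B_i$ with zero components, and so $P=0$. Yet $P$ may well have the finite exchange property, as the one-dimensional space does in the category of linearly compact vector spaces.

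This argument exploits the failure of direct limits to be exact. For a module $M$ the map $\eta\colon M^{(I)}\to M^I$ is injective, so limit terms do not exist unless $M=0$. What remains is a partial operation of infinite summation on the ring $\End(M)$. The finite exchange property depends only on the ring $\End(M)$ \cite{W2,Nic}, while the $\lambda$-exchange property depends on this ring together with its sums of $\lambda$ elements~\cite{ZZ}. Two questions thus arise. The first is that of Crawley and J\'onsson: do the finite sums control the infinite ones? If they do not, is there at least a cardinal $\lambda$ such that the sums of $\lambda$ elements control all the others?

As far as we know, both questions have remained open, and all earlier results point in the positive direction. Injective modules have the exchange property~\cite{W1}, and so do pure-injective ones~\cite{ZZ}. Finite exchange implies full exchange for indecomposable modules~\cite{CJ} and their direct sums~\cite{ZZ}, for quasi-continuous modules~\cite{OR}, and for square-free modules~\cite{N2}. It implies countable exchange for cohopfian modules~\cite{N1}.

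We answer both questions in the negative: \emph{for every infinite cardinal $\kappa$ there is a module which has the $\lambda$-exchange property for all $\lambda<\kappa$, but does not have the $\kappa$-exchange property} (Theorem~\ref{thm:main}). So the $\kappa$-exchange properties, for infinite $\kappa$, are pairwise inequivalent, and all of them are stronger than finite exchange. The endomorphism rings of our modules are simple. Moreover, \emph{such modules exist, for all $\kappa$, over the path algebra of the quiver with two vertices and six parallel arrows, over any field} (Corollary~\ref{cor:kronecker}).

The construction starts from a free summable family $(x_\xi)_{\xi<\kappa}$, which takes over the role of the limit term. We then adjoin, again and again, generators and relations which solve the exchange problem for every family of fewer than $\kappa$ elements. Each relation rewrites a word enclosed between two new letters. This allows us to describe the resulting ring by a normal form, and to see that for $b\ne0$ most of the products $x_\xi b$ have zero left annihilator. That property rules out $\kappa$-exchange.

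Several ideas are borrowed. The normal form is an infinitary relative of Bergman's diamond lemma~\cite{Ber}, and we verify it by van der Waerden's method of acting on reduced words. The shape of the relations was suggested by Ara's theorem~\cite{Ara} that a ring is an exchange ring if the equation $ras=1$ is solvable for every $a\ne0$. The passage from a ring to a module follows the principle, established in~\cite{PS2}, that complete separated rings with a one-sided linear topology are endomorphism rings. The proof of Theorem~\ref{thm:main} does not depend on these results.

\section{Preliminaries}\label{sec:prelim}

We fix a field $k$ and an infinite cardinal $\kappa$. Endomorphisms act on the left, and ``almost all'' means all but finitely many.

Let $M$ be a module and $R=\End(M)$. A family $(a_i)_{i\in I}$ in $R$ is \emph{summable} if every element of $M$ is annihilated by almost all $a_i$. The sum $\sum_i a_i\in R$ is then defined. The families $(r_ia_i)$ and $(a_ir)$ are again summable for all $r_i,r\in R$, and multiplication distributes over sums. In the language of~\cite{PS}, summable families are the terms of the additive monad $\boT(I)=\Hom(M,M^{(I)})$.

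A summable family with sum $1$ will be called a \emph{partition of unity}. An \emph{orthogonal refinement} of it is a partition of unity consisting of pairwise orthogonal idempotents $e_i\in Ra_i$, $i\in I$. The following criterion is due to Zimmermann-Huisgen and Zimmermann~\cite{ZZ}. We include the short proof.

\begin{lem}\label{lem:criterion}
A module $M$ has the $\lambda$-exchange property if and only if every partition of unity in $\End(M)$ indexed by a set of cardinality at most $\lambda$ has an orthogonal refinement.
\end{lem}

\begin{proof}
A partition of unity $(a_i)$ defines a split monomorphism $M\to M^{(I)}$. The exchange property provides submodules $B_i\subset M$ for which the induced map $M\to\bigoplus_iM/B_i$ is an isomorphism. The projections $e_i$ of the corresponding decomposition of $M$ factor through the maps $a_i$, so they form an orthogonal refinement.

Conversely, let $\iota\colon M\to A=\bigoplus_iA_i$ have a retraction $\pi$. Denote the components of these maps by $\iota_i$ and $\pi_i$. The partition of unity $a_i=\pi_i\iota_i$ has an orthogonal refinement $e_i=r_ia_i$, and we may assume $r_i=e_ir_i$. The direct sum of the maps $r_i\pi_i\colon A_i\to e_iM$ is a retraction $A\to\bigoplus_ie_iM=M$ of $\iota$. Its kernel is $\bigoplus_i\ker(r_i\pi_i)$.
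\end{proof}

We next describe the infinite sums which make sense in the presence of one summable family. Let $Z$ be an alphabet containing the set of distinct letters $X=\{x_\xi\mid\xi<\kappa\}$. Words in $Z$ are finite, and the empty word is denoted by $1$. A word $w$ is a \emph{suffix} of each word of the form $sw$.

A set of words $B$ is \emph{bounded} if, for every word $w$, only finitely many of the words $x_\xi w$ are suffixes of elements of $B$. Subsets and finite unions of bounded sets are bounded. If $B$ is bounded, then so are the set of all suffixes of its elements and, for any word $w$, the sets $Bw$ and $\{s\mid sw\in B\}$. A set of words is \emph{thin} if its intersection with every bounded set is finite.

\begin{lem}\label{lem:thin}
Let $S$ be a nonempty thin set. Then $|S|\le\kappa$, and $S$ contains a word which is not a proper suffix of any word in $S$.
\end{lem}

\begin{proof}
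An infinite sequence of words, each a proper suffix of the next, forms a bounded set. This gives the second assertion.

For the first one, it suffices to show that for each word $w$ there are only finitely many letters $z\notin X$ such that $zw$ is a suffix of an element of $S$. Otherwise, choose distinct letters $z_n\notin X$ and words $s_nz_nw\in S$ for $n<\omega$. Any word of the form $x_\xi w'$ which is a suffix of one of these is either a suffix of $w$, or has $z_nw$ as a suffix of $w'$ for a unique $n$. So the chosen words form an infinite bounded subset of $S$, a contradiction.
\end{proof}

By a \emph{series} we mean a formal linear combination $r=\sum_w r_ww$ of words, with coefficients in $k$, whose support $\supp r$ is thin. Its restriction $r|_B=\sum_{w\in B}r_ww$ to a bounded set $B$ is a finite sum. A family of series is \emph{locally finite} if almost all of its members vanish on each bounded set. The coefficientwise sum of such a family is a series. Concatenating a series with a fixed word, on either side, gives a series.

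Suppose that the letters act by linear operators on a vector space $N$, in such a way that the family $(x_\xi)$ is summable. For any $n\in N$, the set
\begin{equation}\label{eq:bounded}
\{w\mid w\cdot n\ne0\}
\end{equation}
is bounded, because $x_\xi\cdot(w\cdot n)\ne0$ whenever $x_\xi w$ is a suffix of one of its elements. Hence every series acts on $N$. This action commutes with all linear maps which commute with the letters.

\section{Rings of series and the failure of exchange}\label{sec:series}

In this section we impose relations of a special form on series. We show that the result is the endomorphism ring of a module, and that this module never has the $\kappa$-exchange property.

A \emph{system of length} $\beta$, where $\beta$ is an ordinal, consists of an increasing chain of alphabets $(Z_\alpha)_{\alpha\le\beta}$ together with the data described below. We require $Z_0=X$, and the chain has to be continuous at limit ordinals. The letters in $Z_{\alpha+1}\setminus Z_\alpha$ are said to have \emph{rank} $\alpha$, and each of them is declared either \emph{opening} or \emph{closing}.

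Along with the data we define, by recursion on $\alpha$, the set $W_\alpha$ of \emph{reduced} words in $Z_\alpha$. An \emph{$\alpha$-stem} is a word of the form $m$ or $hm$, where $m\in W_\alpha$ and $h$ is an opening letter of rank $\alpha$. In both cases we call $m$ its \emph{base}. For every closing letter $v$ of rank $\alpha$ we are given
\begin{enumerate}
\item[(R1)] a set $P_v$ of fewer than $\kappa$ $\alpha$-stems of the form $hm$, called the \emph{pivots} of $v$;
\item[(R2)] for each $p\in P_v$, a scalar $\mu_{p,v}\in k$ and a series $d_{p,v}$ whose support consists of $\alpha$-stems not belonging to $P_v$.
\end{enumerate}
A word is \emph{reduced} if it has no subword $pv$ with $v$ closing and $p\in P_v$. The intended relations are $pv=d_{p,v}v+\mu_{p,v}$.

Given a letter $z$ and a reduced word $w$, put $z*w=zw$ if the word $zw$ is reduced. Otherwise $zw=pvw'$ with $p\in P_v$. This presentation is unique, since $v$ is the first letter of $w$ whose rank is at least that of $z$. In this case we put
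\begin{equation}\label{eq:star}
z*w=d_{p,v}vw'+\mu_{p,v}w'.
\end{equation}
All the words in this series are reduced. Indeed, $vw'$ is reduced. A forbidden subword starting in the base of a stem has only letters from $Z_\alpha$, where $\alpha$ is the rank of $v$, so it would lie inside that base. One starting at an opening letter of rank $\alpha$ would end at $v$, which is excluded by~(R2).

A subset $U\subset W_\alpha$ is \emph{closed} in $W_\alpha$ if, for all $z\in Z_\alpha$ and $w\in W_\alpha$,
\[
\supp(z*w)\cap U\ne\varnothing\quad\Longrightarrow\quad w\in U.
\]
A closed set contains all suffixes of its elements. Unions and intersections of closed sets are closed. A nonempty bounded closed subset of $W_\alpha$ is called an \emph{$\alpha$-tree}.

Let $v$ be a closing letter of rank $\alpha$. An $\alpha$-tree $E$ is \emph{adapted} to $v$ if it contains the base of each pivot $p\in P_v$ such that either $\mu_{p,v}\ne0$ or some word in $\supp d_{p,v}$ has its base in $E$. The system is \emph{admissible} if
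\begin{enumerate}
\item[(R3)] for every $\alpha$ and every closing letter $v$ of rank $\alpha$, each $\alpha$-tree is contained in an $\alpha$-tree adapted to $v$.
\end{enumerate}
For the rest of the section we fix an admissible system of length $\beta$. Its initial segments are admissible systems as well, so all the results apply to them.

\begin{lem}\label{lem:trees}
Every bounded subset $B\subset W_\beta$ is contained in a $\beta$-tree.
\end{lem}

\begin{proof}
We argue by induction on $\beta$, and we may assume that $B$ is nonempty and contains the suffixes of its elements. We construct $\alpha$-trees $T_\alpha\supset B\cap W_\alpha$ for $\alpha\le\beta$ such that $T_\alpha\cap W_{\alpha'}=T_{\alpha'}$ whenever $\alpha'<\alpha$. Put $T_0=B\cap W_0$. At a limit ordinal take the union. It is bounded and closed, because for $w\in W_\alpha$ and $z\in Z_\alpha$ both $x_\xi w$ and $\supp(z*w)$ lie in $W_\alpha$.

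Suppose that $T_\alpha$ is given and $\alpha<\beta$. Every word in $W_{\alpha+1}$ is uniquely of the form $s\nu$, where $s\in W_\alpha$ and $\nu$ is a reduced word which is empty or begins with a letter of rank $\alpha$. Conversely, all such words $s\nu$ are reduced. Put $E_1=T_\alpha$. For each nonempty $\nu$, use the inductive hypothesis to choose an $\alpha$-tree $E_\nu$ containing $\{s\in W_\alpha\mid s\nu\in B\}$. If $\nu$ begins with a closing letter, we choose $E_\nu$ adapted to that letter, as we may by~(R3).

Define $T=T_{\alpha+1}$ by recursion on the length of words: $s\nu\in T$ if and only if $s\in E_\nu$ and either $\nu=1$, or $\nu=zw$ with $z$ a letter and $w\in T$. Then $T$ contains the suffixes of its elements, $T\supset B\cap W_{\alpha+1}$, and $T\cap W_\alpha=T_\alpha$. It is bounded, since $x_\xi s\nu\in T$ implies $x_\xi s\in E_\nu$.

It remains to check that $T$ is closed. For $z\in Z_\alpha$ we have $z*(s\nu)=(z*s)\nu$, so the condition follows from the closedness of $E_\nu$. Let $z$ have rank $\alpha$, and let $\supp(z*w)$ meet $T$. If $zw$ is reduced, then $w\in T$. Otherwise $w=mvw'$ with $p=zm\in P_v$. All the words in~\eqref{eq:star} have the suffix $w'$, so $w'\in T$. Moreover, either $\mu_{p,v}\ne0$ or some word in $\supp d_{p,v}$ has its base in $E_{vw'}$. As $E_{vw'}$ is adapted to $v$, we get $m\in E_{vw'}$, and hence $w\in T$.
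\end{proof}

For a $\beta$-tree $T$, let $N_T$ be the vector space with basis $T$. We write $1_T$ for the empty word considered as an element of $N_T$. The letters act on $N_T$ by $z\cdot w=(z*w)|_T$. The family $(x_\xi)$ is summable, because $x_\xi*w=x_\xi w$ and $T$ is bounded. Hence all series act on $N_T$. The closedness of $T$ says that
\begin{equation}\label{eq:action}
z\cdot(w|_T)=(z*w)|_T\qquad\text{for all } w\in W_\beta.
\end{equation}
It follows that the restriction maps $N_{T'}\to N_T$ for $T\subset T'$ commute with the letters. It also follows that $s\cdot(w|_T)=(sw)|_T$ whenever the word $sw$ is reduced.

Let $M_\beta=\bigoplus_TN_T$, where $T$ runs over all $\beta$-trees. Let $\Lambda_\beta$ be the algebra of all linear endomorphisms of $M_\beta$ commuting with the letters. Finally, let $R_\beta$ be the space of all series supported in $W_\beta$. By the above,
\begin{equation}\label{eq:evaluate}
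r\cdot1_T=r|_T\qquad\text{for all } r\in R_\beta.
\end{equation}

\begin{prop}\label{prop:ring}
The action of series identifies $R_\beta$ with the ring $\End_{\Lambda_\beta}(M_\beta)$. Moreover:
\begin{enumerate}
\item[(a)] the relations $pv=d_{p,v}v+\mu_{p,v}$ hold in this ring;
\item[(b)] a family in $R_\beta$ is summable if and only if it is locally finite, and then its sum is the coefficientwise one;
\item[(c)] the elements of $R_\beta$ vanishing on a given closed set form a left ideal;
\item[(d)] $R_\alpha$ is a subring of $R_\beta$ for every $\alpha<\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
We first check that the relations in~(a) hold between operators on $N_T$. Let $p=hm\in P_v$ and $w\in T$. The word $mvw$ is reduced, so~\eqref{eq:action} gives
\[
(pv)\cdot w=h\cdot\bigl((mvw)|_T\bigr)=(d_{p,v}vw+\mu_{p,v}w)|_T=(d_{p,v}v+\mu_{p,v})\cdot w.
\]
Consequently, the series $z*s$ acts in the same way as the word $zs$, for every letter $z$ and every reduced word $s$.

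The map $R_\beta\to\End_{\Lambda_\beta}(M_\beta)$ is injective by~\eqref{eq:evaluate} and Lemma~\ref{lem:trees}. Let $\varphi$ be any $\Lambda_\beta$-endomorphism of $M_\beta$. It preserves the summands $N_T$ and commutes with all the maps $N_{T'}\to N_T$ which commute with the letters. In particular, the vectors $\varphi(1_T)$ are compatible under restriction. By Lemma~\ref{lem:trees}, there is a series $r\in R_\beta$ with $\varphi(1_T)=r|_T$ for all $T$.

Given $n\in N_T$, choose a tree $T'$ containing all the reduced words in the bounded set~\eqref{eq:bounded}. The linear map $\psi\colon N_{T'}\to N_T$, $s\mapsto s\cdot n$, commutes with the letters, since $\psi(z\cdot s)=(z*s)\cdot n=z\cdot(s\cdot n)$. Therefore
\[
\varphi(n)=\varphi\psi(1_{T'})=\psi\varphi(1_{T'})=\psi(r\cdot1_{T'})=r\cdot n.
\]
This proves the first assertion and~(a).

Part~(b) follows from~\eqref{eq:evaluate}, Lemma~\ref{lem:trees} and the boundedness of~\eqref{eq:bounded}. A closed set $U$ is the union of the trees contained in it. So a series vanishes on $U$ if and only if it annihilates $1_T$ for all trees $T\subset U$, which gives~(c).

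For~(d), let $T$ be a $\beta$-tree. Then $T\cap W_\alpha$ is an $\alpha$-tree, and the inclusion $N_{T\cap W_\alpha}\subset N_T$ commutes with the letters from $Z_\alpha$. Hence for $r,r'\in R_\alpha$ the restriction $(rr')|_T=r\cdot(r'|_T)$ is the same whichever of the two rings the product is taken in.
\end{proof}

Note that a product of two series is given by concatenation whenever all the concatenated words are reduced. This applies to $x_\xi r$ and $rx_\xi$ for every $r\in R_\beta$, since a forbidden word begins with an opening letter and ends with a closing one.

The next proposition is the reason for restricting the number of pivots in~(R1).

\begin{prop}\label{prop:annihilator}
Let $b\in R_\beta$ be nonzero. Then for all $\xi<\kappa$, with fewer than $\kappa$ exceptions, the element $x_\xi b$ has zero left annihilator in $R_\beta$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:thin}, there is a word $w\in\supp b$ which is not a proper suffix of another word in $\supp b$. Let $Y$ consist of $w$ and of all the words $mvw'$, where $vw'$ is a suffix of $w$, the letter $v$ is closing, and $m$ is the base of a pivot of $v$. Then $Y\subset W_\beta$ and $|Y|<\kappa$. Choose a tree $T_y\ni y$ for each $y\in Y$, and put $U=\bigcup_{y\in Y}T_y$.

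The family $(x_\xi b)$ is summable, so almost all of its members vanish on each $T_y$. A union of fewer than $\kappa$ finite sets has fewer than $\kappa$ elements. Hence, with fewer than $\kappa$ exceptions, an index $\xi$ has the following two properties: the series $x_\xi b$ vanishes on $U$, and the letter $x_\xi$ does not occur in any word of $Y$. Fix such an index.

The word $sx_\xi w$ is reduced for every $s\in W_\beta$. Indeed, a forbidden subword $pv$ would contain the displayed letter $x_\xi$. Then $v$ would lie in $w$, and $x_\xi$ would occur in a word of $Y$.

We claim that the set $U'=U\cup W_\beta x_\xi w$ is closed. As $U$ is closed, we only need to consider a letter $z$ and a reduced word $y$ such that some word in $\supp(z*y)$ has the suffix $x_\xi w$. If $zy$ is reduced, then either $y=w\in U$ or $y$ has the suffix $x_\xi w$. Otherwise $y=mvw'$ with $zm\in P_v$, and the word in question is either $w'$ or has the suffix $vw'$. Since $v\ne x_\xi$, there are two possibilities. Either $x_\xi w$ is a suffix of $w'$, and then $y\in W_\beta x_\xi w$; or $vw'$ is a suffix of $w$, and then $y\in Y\subset U$. This proves the claim.

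The series $x_\xi b-b_wx_\xi w$ is supported on the words $x_\xi w'$ with $w'\in\supp b\setminus\{w\}$. These do not lie in $U$ by the choice of $\xi$, and they do not lie in $W_\beta x_\xi w$ by the choice of $w$. By Proposition~\ref{prop:ring}(c), for every $r\in R_\beta$ the product $rx_\xi b$ agrees on $U'$ with
\[
b_w\,rx_\xi w=b_w\sum\nolimits_sr_s\,sx_\xi w.
\]
So $rx_\xi b\ne0$ if $r\ne0$.
\end{proof}

\begin{thm}\label{thm:failure}
For any admissible system of length $\beta$, the $\Lambda_\beta$-module $M_\beta$ does not have the $\kappa$-exchange property.
\end{thm}

\begin{proof}
The elements $x_\xi$, $\xi<\kappa$, together with $x_\infty=1-\sum_\xi x_\xi$, form a partition of unity. Suppose that it has an orthogonal refinement $e_\xi=r_\xi x_\xi$, $e_\infty=r_\infty x_\infty$. Let $b$ be a nonzero member of the refinement. Then $r_\xi x_\xi b=0$ for all $\xi$ with at most one exception. By Proposition~\ref{prop:annihilator}, there is an index $\zeta<\kappa$ with $r_\zeta=0$. Now compare the coefficients in
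\[
1=r_\infty+\sum\nolimits_{\xi<\kappa}(r_\xi-r_\infty)x_\xi.
\]
The empty word has coefficient $1$ in $r_\infty$, and the words $x_\zeta^{n+1}$ and $x_\zeta^n$ have equal coefficients in $r_\infty$ for all $n\ge0$. So $\supp r_\infty$ contains the infinite bounded set $\{x_\zeta^n\mid n\ge0\}$, which is impossible. It remains to apply Lemma~\ref{lem:criterion}.
\end{proof}

\section{Small sums versus large sums}\label{sec:small}

We now show that admissible relations are nevertheless flexible enough to refine every partition of unity with fewer than $\kappa$ members.

Fix an admissible system of length $\alpha$ and a partition of unity $(a_i)_{i\in I}$ in $R_\alpha$, where $I$ is an ordinal smaller than $\kappa$. For $t\in M_\alpha$, consider the finite set
\[
S(t)=\{i\in I\mid a_i\cdot t\ne0\}.
\]
It is nonempty if $t\ne0$. Let $t$ be a nonzero vector lying in one of the summands $N_E$. We call $t$ \emph{linked} if the following holds: whenever $(\lambda_i)\in k^I$ is such that the vector $t'=\sum_i\lambda_ia_i\cdot t$ satisfies $a_l\cdot t'=\lambda_la_l\cdot t$ for all $l\in I$, the function $i\mapsto\lambda_i$ is constant on $S(t)$.

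Consider the equivalence relation on $I$ generated by declaring $i$ and $j$ equivalent when they both belong to $S(t)$ for some linked vector $t$. For an equivalence class $K$, put $\varepsilon_K=\sum_{i\in K}a_i$.

\begin{lem}\label{lem:linked}
The linked vectors span $M_\alpha$. The elements $\varepsilon_K$ are pairwise orthogonal idempotents with sum $1$. We have $a_i\varepsilon_K=a_i$ for $i\in K$, and $a_i\varepsilon_K=0$ for $i\notin K$.
\end{lem}

\begin{proof}
Suppose that a nonzero vector $t\in N_E$ is not linked. Let $(\lambda_i)$ and $t'\in N_E$ witness this, with $\lambda_i\ne\lambda_j$ for some $i,j\in S(t)$. Then $t$ is a linear combination of $t'-\lambda_it$ and $t'-\lambda_jt$. The sets $S(t'-\lambda_it)$ and $S(t'-\lambda_jt)$ are proper subsets of $S(t)$. So the first assertion follows by induction on $|S(t)|$.

For a linked vector $t$, either $S(t)\subset K$ and $\varepsilon_K\cdot t=t$, or $S(t)\cap K=\varnothing$ and $\varepsilon_K\cdot t=0$. Hence the remaining identities hold on all linked vectors.
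\end{proof}

Call the least element of each class its \emph{root}, and let $I'\subset I$ be the set of the indices which are not roots.

\begin{prop}\label{prop:extension}
There are new opening letters $h_l$ $(l\in I)$ and closing letters $v_j$ $(j\in I')$ of rank $\alpha$, with data satisfying \textup{(R1)--(R3)}, and an element $\theta\in R_\alpha$, with the following property. Take any admissible system of length $\beta>\alpha$ which extends the given one and includes these letters and data. Then the elements
\[
g_i=1+h_i-\sum\nolimits_{l\in I}h_la_l\qquad(i\in I)
\]
of the ring $R_\beta$ satisfy $g_ia_i\theta v_j=\delta_{ij}$ for all $i,j\in I'$.
\end{prop}

\begin{proof}
\emph{Step 1: the element $\theta$.}
We choose linked vectors $t_\gamma\in N_{E_\gamma}$ by transfinite recursion, and write $S_\gamma=S(t_\gamma)$. Let $J_\gamma$ be the union of the set of roots and of the sets $S_{\gamma'}$ with $\gamma'<\gamma$. If $J_\gamma\ne I$, then some class has elements both inside and outside $J_\gamma$. So we can choose $t_\gamma$ such that $S_\gamma$ meets both $J_\gamma$ and its complement. The process stops at an ordinal $\sigma$, and the nonempty finite sets $I_\gamma=S_\gamma\setminus J_\gamma$, $\gamma<\sigma$, form a partition of $I'$. In particular, $\sigma<\kappa$.

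View each $t_\gamma$ as a series with finite support, and put
\[
\theta=\sum\nolimits_{\gamma<\sigma}t_\gamma x_\gamma\in R_\alpha.
\]
For $r\in R_\alpha$, the series $r\theta=\sum_\gamma(rt_\gamma)x_\gamma$ is obtained by concatenation. Hence
\begin{equation}\label{eq:theta}
(r\theta)|_{E_\gamma x_\gamma}=(r\cdot t_\gamma)\,x_\gamma,
\end{equation}
where $r\cdot t_\gamma$ is computed in $N_{E_\gamma}$.

Put $c_{li}=(\delta_{li}-a_l)a_i$. For $i\in I'$, define a formal linear combination of $\alpha$-stems
\[
f_i=a_i\theta+\sum\nolimits_{l\in I}h_l(c_{li}\theta).
\]
Given an $\alpha$-tree $E$, let $F(E)$ be the finite set of all $i\in I'$ with $(a_i\theta)|_E\ne0$. We have $(c_{li}\theta)|_E=(\delta_{li}-a_l)\cdot\bigl((a_i\theta)|_E\bigr)$. Therefore only finitely many words in $\supp f_i$ have their base in $E$, and
\begin{equation}\label{eq:inactive}
\text{no word in $\supp f_i$ has its base in $E$ if $i\notin F(E)$.}
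\end{equation}
The bases of a bounded set of stems lie in an $\alpha$-tree, by Lemma~\ref{lem:trees}. So $(f_i)_{i\in I'}$ is a locally finite family of series.

\smallskip
\emph{Step 2: the pivots.}
For each $\gamma$, the finitely supported families $(c_{li}\cdot t_\gamma)_{l\in I}$, indexed by $i\in I_\gamma$, are linearly independent. Indeed, let $(\lambda_i)$ be the coefficients of a linear relation, extended by zero outside $I_\gamma$. The relation says that $t'=\sum_i\lambda_ia_i\cdot t_\gamma$ satisfies $a_l\cdot t'=\lambda_la_l\cdot t_\gamma$ for all $l\in I$. As $t_\gamma$ is linked, $(\lambda_i)$ is constant on $S_\gamma$. It vanishes on the nonempty set $S_\gamma\cap J_\gamma$, so it is zero.

For a word $p=h_lmx_\gamma$ with $m\in E_\gamma$, let $C_{p,i}$ be the coefficient of $p$ in $f_i$. By~\eqref{eq:theta}, this is the coefficient of $m$ in $c_{li}\cdot t_\gamma$. Thus $C_{p,i}=0$ for $i\notin S_\gamma$. By the independence just proved, we can choose a set $Q_\gamma$ of $|I_\gamma|$ such words for which the square matrix $(C_{p,i})_{p\in Q_\gamma,\,i\in I_\gamma}$ is invertible. Put $Q=\bigcup_{\gamma<\sigma}Q_\gamma$. Then $|Q|=|I'|<\kappa$.

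For a set $\Gamma\subset\sigma$, write $I_\Gamma=\bigcup_{\gamma\in\Gamma}I_\gamma$ and $Q_\Gamma=\bigcup_{\gamma\in\Gamma}Q_\gamma$. Call $\Gamma$ \emph{saturated} if it is finite and $S_\gamma\cap I'\subset I_\Gamma$ for all $\gamma\in\Gamma$. The finite set $S_\gamma\cap I'$ is contained in $\bigcup_{\gamma'\le\gamma}I_{\gamma'}$. So, by induction on $\gamma$, every $\gamma$ belongs to a saturated set. Finite unions of saturated sets are saturated.

If $\Gamma$ is saturated, the rows of the matrix $C=(C_{p,i})_{p\in Q,\,i\in I'}$ indexed by $Q_\Gamma$ vanish outside $I_\Gamma$. They form a block triangular matrix with invertible diagonal blocks, so they are a basis of $k^{I_\Gamma}$. It follows that the rows of $C$ are a basis of $k^{(I')}$. Hence $C$ has a row-finite inverse $D=(D_{i,p})$, and
\begin{equation}\label{eq:inverse}
D_{i,p}=0\quad\text{if $\Gamma$ is saturated, $i\in I_\Gamma$ and $p\notin Q_\Gamma$.}
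\end{equation}

For $p\in Q$, consider the series $\tilde f_p=\sum_{i\in I'}D_{i,p}f_i$. The coefficient of $p'\in Q$ in $\tilde f_p$ is $\delta_{p'p}$. Therefore the data
\[
P_{v_j}=Q,\qquad d_{p,v_j}=p-\tilde f_p,\qquad\mu_{p,v_j}=D_{j,p}\qquad(j\in I')
\]
satisfy (R1) and~(R2).

\smallskip
\emph{Step 3: condition \textup{(R3)}.}
Given $j\in I'$ and an $\alpha$-tree $E$, choose a saturated set $\Gamma$ with $F(E)\cup\{j\}\subset I_\Gamma$. Consider the bounded set
\[
E'=E\cup\bigcup\nolimits_{\gamma\in\Gamma}E_\gamma x_\gamma.
\]
It is closed in $W_\alpha$. To see this, suppose that $\supp(z*w)$ meets $E_\gamma x_\gamma$. If $w$ is empty, then $w\in E$. Otherwise, inspection of~\eqref{eq:star} shows that $w=w_1x_\gamma$ and $z*w=(z*w_1)x_\gamma$. Then $w_1\in E_\gamma$, since $E_\gamma$ is closed.

By~\eqref{eq:theta}, we have $F(E')=F(E)\cup\bigcup_{\gamma\in\Gamma}(S_\gamma\cap I')\subset I_\Gamma$. If $p\in Q_\Gamma$, the base of $p$ lies in $E'$. If $p\in Q\setminus Q_\Gamma$, then~\eqref{eq:inverse} shows that $\mu_{p,v_j}=0$ and that $\tilde f_p$ involves only the $f_i$ with $i\notin I_\Gamma$. By~\eqref{eq:inactive}, no word in $\supp d_{p,v_j}\subset\supp\tilde f_p$ has its base in $E'$. So $E'$ is adapted to $v_j$.

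\smallskip
\emph{Step 4: the relations.}
In the ring $R_\beta$ we have $f_i=g_ia_i\theta$. Proposition~\ref{prop:ring}(a) gives $\tilde f_pv_j=D_{j,p}$ for all $p\in Q$ and $j\in I'$. Fix $j$ and a vector $n\in M_\beta$. The vectors $n_i=(f_iv_j-\delta_{ij})\cdot n$, $i\in I'$, are almost all zero, and $\sum_iD_{i,p}n_i=0$ for every $p\in Q$. The rows of $D$ are linearly independent, so all the $n_i$ vanish. Thus $f_iv_j=\delta_{ij}$.
\end{proof}

\begin{lem}\label{lem:refinement}
In the situation of Proposition~\ref{prop:extension}, the partition of unity $(a_i)_{i\in I}$ has an orthogonal refinement in $R_\beta$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:ring}(b),(d), the family $(a_i)$ is a partition of unity in $R_\beta$, and the identities of Lemma~\ref{lem:linked} hold there. Put $u_i=g_ia_i$. The definition of $g_i$ gives $\sum_{i\in I}u_i=1$.

Fix a class $K$ with root $o$, and write $\varepsilon=\varepsilon_K$ and $K'=K\setminus\{o\}$. We have $u_i\varepsilon=u_i$ for $i\in K$ and $u_i\varepsilon=0$ for $i\notin K$. Hence $\sum_{i\in K}u_i=\varepsilon$. The elements $b_j=\varepsilon\theta v_j$ satisfy $u_ib_j=\delta_{ij}$ for $i,j\in K'$. Put
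\[
q=\varepsilon-\sum\nolimits_{j\in K'}b_ju_j\in\varepsilon R_\beta\varepsilon.
\]
Then $u_iq=0$ for $i\in K'$. Therefore $q^2=q$ and $u_oq=\varepsilon q=q$. Now define
\[
e_o=qu_o,\qquad e_j=(1-e_o)b_ju_j\quad(j\in K').
\]
We have $e_oq=q$, $e_o^2=e_o$, and $u_ie_o=0$ for $i\in K'$. It follows that $e_oe_j=e_je_o=0$ and $e_ie_j=\delta_{ij}e_j$ for $i,j\in K'$. Furthermore,
\[
\sum\nolimits_{i\in K}e_i=e_o+(1-e_o)(\varepsilon-q)=\varepsilon.
\]
Each $e_i$ with $i\in K$ belongs both to $R_\beta a_i$ and to $\varepsilon_KR_\beta\varepsilon_K$. So the idempotents obtained from different classes are orthogonal, and together they form the desired refinement.
\end{proof}

We can now put the pieces together.

\begin{thm}\label{thm:main}
Let $k$ be a field and $\kappa$ an infinite cardinal. There exist a $k$-algebra $\Lambda$ and a $\Lambda$-module $M$ such that
\begin{enumerate}
\item[(i)] $M$ has the $\lambda$-exchange property for every cardinal $\lambda<\kappa$;
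\item[(ii)] $M$ does not have the $\kappa$-exchange property;
\item[(iii)] for every nonzero $a\in\End_\Lambda(M)$ there are $r,s\in\End_\Lambda(M)$ with $ras=1$. In particular, $\End_\Lambda(M)$ is a simple ring.
\end{enumerate}
\end{thm}

\begin{proof}
We build an admissible system of length $\beta=\kappa^+$ by recursion, starting from $Z_0=X$ and taking unions at limit ordinals. Suppose that the system of length $\alpha$ has been constructed. For every partition of unity in $R_\alpha$ indexed by an ordinal smaller than $\kappa$, we add the letters and data of rank $\alpha$ provided by Proposition~\ref{prop:extension}, using disjoint sets of letters for different partitions. The conditions (R1)--(R3) concern one closing letter at a time, so the resulting system is admissible.

Put $M=M_\beta$ and $\Lambda=\Lambda_\beta$. By Proposition~\ref{prop:ring}, $\End_\Lambda(M)=R_\beta$. Assertion~(ii) is Theorem~\ref{thm:failure}.

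Consider a partition of unity in $R_\beta$ with fewer than $\kappa$ members. By Lemma~\ref{lem:thin}, its members involve at most $\kappa$ letters. So they all belong to $R_\alpha$ for some $\alpha<\kappa^+$. By Proposition~\ref{prop:ring}(b), they form a partition of unity in $R_\alpha$. Lemma~\ref{lem:refinement} provides an orthogonal refinement, and Lemma~\ref{lem:criterion} gives~(i).

For~(iii), use Proposition~\ref{prop:annihilator} to find $\xi$ such that $a'=x_\xi a$ has zero left annihilator. If $a'$ is idempotent, then $a'=1$ and we are done. Otherwise consider the partition of unity $a_0=1-a'$, $a_1=a'$ in a suitable $R_\alpha$. By Lemma~\ref{lem:linked}, the indices $0$ and $1$ are equivalent, so $I'=\{1\}$. Proposition~\ref{prop:extension} gives $g_1x_\xi a\theta v_1=1$.
\end{proof}

The algebra $\Lambda$ is large and depends on $\kappa$, but a standard embedding removes this dependence. We use the following special case of the main theorem of G\"obel and May~\cite{GM}: for every field $k$ and every infinite cardinal $\lambda$, there is a $k$-vector space of dimension $\lambda$ with four subspaces such that every endomorphism preserving these subspaces is a scalar.

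\begin{cor}\label{cor:kronecker}
In Theorem~\ref{thm:main}, one can take for $\Lambda$ the path algebra over $k$ of the quiver with two vertices and six parallel arrows.
\end{cor}

\begin{proof}
Let $M$ and $\Lambda$ be as in the proof of the theorem. The set $\Lambda$ is infinite, since it contains the projections onto the summands $N_T$. Choose a vector space $V$ with a basis $(y_c)_{c\in\Lambda}$ and four subspaces as above, and let $\pi_1,\dots,\pi_4$ be projections of $V$ onto these subspaces.

Place $M\otimes_kV$ at both vertices of the quiver. Assign to the six arrows the identity, the four maps $1\otimes\pi_n$, and the map $m\otimes y_c\mapsto cm\otimes y_c$. An endomorphism of this representation is an operator $\varphi$ on $M\otimes_kV$ commuting with the last five maps. Write $\varphi$ as a matrix with entries in $\End_k(V)$ with respect to a basis of $M$. It commutes with the maps $1\otimes\pi_n$ if and only if all the entries are scalars, that is, $\varphi=r\otimes1$ for some $r\in\End_k(M)$. It then commutes with the last map if and only if $r$ is $\Lambda$-linear.

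So $r\mapsto r\otimes1$ is an isomorphism of endomorphism rings. It preserves and reflects summable families and their sums. By Lemma~\ref{lem:criterion}, the new module has the same exchange properties as $M$.
\end{proof}

\begin{rem}
Already for $\kappa=\aleph_0$ the modules constructed here are uncountable, and they are always modules over algebras over a field. We do not know whether finite exchange implies full exchange for countable modules, or for abelian groups.
\end{rem}

\end{document}
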